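\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\Cat}{{\mathsf{Cat}}}
\newcommand{\Park}{{\mathsf{Park}}}
\newcommand{\PF}{{\mathsf{PF}}}
\newcommand{\area}{{\mathsf{area}}}
\newcommand{\dinv}{{\mathsf{dinv}}}
\newcommand{\stat}{{\mathsf{stat}}}
\newcommand{\cstat}{{\mathsf{cstat}}}
\newcommand{\arm}{{\mathsf{arm}}}
\newcommand{\leg}{{\mathsf{leg}}}
\newcommand{\lead}{{\mathsf{lead}}}
\newcommand{\geo}{{\mathrm{geo}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

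\begin{document}


\title[A rational shuffle theorem in types $B$, $C$ and $D$]
{A rational shuffle theorem in types $B$, $C$ and $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a Weyl group of rank $n$ and let $p$ be coprime to its Coxeter number. Oblomkov and Yun attached to this data a bigraded $W$-module of dimension $p^n$, using the perverse filtration on the cohomology of an affine Springer fiber. Its invariants give the {\sf rational $q,t$-Catalan number} of $(W,p)$. We prove a positive combinatorial formula for the bigraded character of this module in types $B$, $C$ and $D$, for {\bf every} $p$. The formula is a sum over labeled lattice paths, and a half turn of the path exchanges the exponents of $q$ and $t$. The proof rests on a result that holds for all Weyl groups: the cohomological filtration is the unique filtration of the simple Cherednik module $L_{p/h}$, up to shift, that maximizes an explicit number which we call the {\sf energy}.
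\end{abstract}
\maketitle

\section{Motivation}
\label{Motivation}

The {\sf rational Catalan number}
$$\Cat(W,p)=\prod_{i=1}^n\frac{p+d_i-1}{d_i}$$
depends on a Weyl group $W$ with degrees $d_1,\dots,d_n$ and on a positive integer $p$ coprime to the Coxeter number $h$. Armstrong, Rhoades and Williams \cite{ARW} proposed to develop Catalan combinatorics for all such pairs, along both a ``type axis'' and a ``parameter axis''. In this paper we do so for the $q,t$-Catalan numbers and the $q,t$-enumeration of parking functions, in types $B$, $C$, $D$ and along the whole parameter axis.

In type $A$ the subject grew out of Haiman's work on diagonal coinvariants \cite{Haiman}. Three of its main results are:
\begin{enumerate}
\item a formula for the $q,t$-Catalan number as a sum over Dyck paths \cite{GH},
\item the shuffle theorem, which gives the full bigraded character as a sum over parking functions \cite{CM}, and
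\item the rational shuffle theorem \cite{Mellit}, which treats every $p$, using statistics from \cite{LW,Hikita,GMV,ALW}.
\end{enumerate}
Even for (1), a bijection explaining the symmetry between $q$ and $t$ has been announced only very recently; see \cite{BHLY,Hawkes}.

In other types one has modules, and the difficulty is to find statistics. For $p=h+1$ a module was constructed by Gordon \cite{Gordon}. For $p=mh+1$, Stump \cite{Stump} defined $q,t$-Catalan numbers using diagonal alternants, computed them for dihedral groups, and asked for a pair of statistics in general. Sulzgruber and Thiel \cite{ST} extended area, dinv and the zeta map to the classical types. Recently Oblomkov \cite{Oblomkov} studied the Fuss case in type $B$ and proposed conjectural lattice path statistics there. For arbitrary $p$, Galashin, Lam, Trinh and Williams \cite{GLTW} constructed noncrossing objects and left the $q,t$-level as a problem.

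The definition that we use comes from Oblomkov and Yun \cite{OY}, and it makes sense for every Weyl group and every $p$. They realize the simple module $L_{p/h}$ of the rational Cherednik algebra on the cohomology of an affine Springer fiber, where it acquires two gradings, cohomological and perverse. In type $A$ this is the geometric filtration of Gorsky, Oblomkov, Rasmussen and Shende \cite{GORS}; see \cite{OY2,Ma} for its relation to the usual rational $q,t$-Catalan numbers.

Our main result (Theorem~\ref{main}) computes the bigraded character in types $B$, $C$ and $D$. For instance, the Hilbert series is
$$\sum_{\mu\in\{0,\dots,p-1\}^n}q^{\area(\mu)+\dinv(\mu)}\;t^{\area(\mu^*)+\dinv(\mu^*)},$$
where $\mu\mapsto\mu^*$ is reversal followed by complementation. There is no congruence condition on $p$, and $p<h$ is allowed. We know of no earlier formula of this kind, even a conjectural one, for general $p$ outside type $A$.

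The proof uses no symmetric function theory. We assign a number, the energy, to each filtration of $L_{p/h}$, and we bound it above in two ways by a convexity argument. The first bound comes from a basis indexed by alcoves. It holds for every Weyl group, and only the cohomological filtration attains it (Theorem~\ref{extremal}). The second comes from the Dunkl--Opdam basis \cite{DO,Griffeth}, which exists in the classical types and respects the perverse grading. The two bounds turn out to be equal. So the cohomological filtration attains the second one too, and this determines its character. The idea of singling out a filtration by a stability condition is modeled on King \cite{King} and Simpson \cite{Simpson}. The convexity is that of the Lov\'asz extension of a submodular function \cite{Lovasz}.

Section~\ref{Numbers} defines the polynomials and states the results that we quote. Section~\ref{Parking} gives the statistics and the formula. Section~\ref{Energy} treats the energy for all Weyl groups, and Section~\ref{Classical} proves the formula. We do not obtain statistics in the exceptional types, and we do not compare the polynomials here with those defined by diagonal alternants.

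\section{Rational $q,t$-Catalan Numbers}
\label{Numbers}

We write $u_+=\max(u,0)$, and $[\,\cdot\,]$ is $1$ or $0$ according as the enclosed statement is true or false.

\subsection{Weyl Groups}
Let $\Phi$ be an irreducible reduced crystallographic root system of rank $n$, viewed as a set of linear forms on a Euclidean space $V$. Let $W$ be its Weyl group and $h$ its Coxeter number. Fix $p\geq1$ coprime to $h$ and put
$$c=p/h,\qquad \delta=n(p-1)/2.$$
The {\sf affine roots} are the functions $\alpha+m$ with $\alpha\in\Phi$ and $m\in\ZZ$. The simple ones are $\alpha_1,\dots,\alpha_n$ and $\alpha_0=1-\theta$, where $\theta$ is the highest root. They satisfy $\sum_{i=0}^na_i\alpha_i=1$ for positive integers $a_i$ with sum $h$. They cut out the {\sf fundamental alcove} $A$, and their reflections $s_0,\dots,s_n$ generate the affine Weyl group $\hat W$. An affine root is {\sf positive} if it is positive on $A$.

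Let $\omega_0\in V$ be the point where $\alpha_1=\dots=\alpha_n=c$. By coprimality no affine root vanishes at $\omega_0$. The affine roots taking the value $c$ there are $\alpha_1,\dots,\alpha_n$ and $p-\theta$, which are the walls of $pA$. Define
$$\Omega=\{w\omega_0: w\in\hat W,\ w^{-1}A\subseteq pA\}.$$
This set has $p^n$ elements. A point $\omega\in\hat W\omega_0$ lies in $\Omega$ exactly when every affine root $\beta$ with $\beta(\omega)=c$ is positive. Hence for $\omega\in\Omega$ we have $\alpha_i(\omega)\neq0,-c$, and $s_i\omega\in\Omega$ if and only if $\alpha_i(\omega)\neq c$. In that case we call $\{\omega,s_i\omega\}$ an {\sf $i$-pair}. Pairs correspond to adjacent alcoves of $pA$, so they connect $\Omega$.

Let $\dim(\omega)$ be the number of negative affine roots $\beta$ with $0<\beta(\omega)<c$. Since $s_i$ permutes the negative roots other than $-\alpha_i$, an $i$-pair with $\alpha_i(\omega)>0$ satisfies
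\begin{equation}
\label{dimstep}
\dim(s_i\omega)-\dim(\omega)=[\alpha_i(\omega)<c].
\end{equation}

\subsection{The Cherednik Module}
Let $\CC[x]$ be the symmetric algebra of $V\otimes\CC$, and write $x_\lambda$ for $\lambda\in V$ regarded as an element of it. For $\xi\in V^*$ the {\sf Dunkl operator} is
$$D_\xi=\partial_\xi-c\sum_{\alpha\in\Phi^+}\frac{\xi(\alpha^\vee)}{x_{\alpha^\vee}}(1-s_\alpha).$$
Let $L=L_{p/h}$ be the simple graded quotient of $\CC[x]$ under the $x_\lambda$, the $D_\xi$ and $W$. It is known \cite{BEG,Rouquier,GG} that $L$ is the quotient of $\CC[x]$ by a regular sequence of $n$ forms of degree $p$ which span a copy of the reflection representation. Thus $\dim L=p^n$, and the socle of the ring $L$ is its one-dimensional component of degree $2\delta$.

By a {\sf filtration} we mean an increasing chain of subspaces $(F_j)_{j\in\ZZ}$ that is zero for $j\ll0$ and everything for $j\gg0$. We write $\gr_j=F_j/F_{j-1}$.

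\begin{defn}
A filtration $F$ of $L$ is {\sf admissible} if every $F_j$ is stable under $W$ and the $x_\lambda$, and $D_\xi F_j\subseteq F_{j+1}$ for all $\xi$ and $j$.
\end{defn}

\subsection{Affine Springer Fibers}
Let $G$ be the simply connected group with root system $\Phi$. Consider the element $\gamma=e_{\alpha_1}+\dots+e_{\alpha_n}+\varpi^pe_{-\theta}$ of $\mathfrak g(\!(\varpi)\!)$. Let $X$ be its Springer fiber in the affine flag variety. For $0\leq i\leq n$ let $X_i$ be its Springer fiber in the partial affine flag variety of the minimal parahoric subgroup attached to $s_i$. All the geometry that we need is contained in the following statement.

\begin{thm}
\label{quoted}
\begin{enumerate}
\item {\rm(\cite{GKM}; see also \cite{Sommers} and \cite[\S5]{OY})} The variety $X$ is paved by affine spaces, one of dimension $\dim(\omega)$ for each $\omega\in\Omega$. The same holds for $X_i$, using only those $\omega$ with $\alpha_i(\omega)>0$.
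\item {\rm(\cite{Lusztig})} The group $\hat W$ acts on $H^*(X)$, and $H^*(X)^{s_i}=H^*(X_i)$.
\item {\rm(\cite[\S8]{OY})} The equivariant cohomology $H^*_{\CC^*}(X)$ has a $\hat W$-stable {\sf perverse filtration} $P$, which begins in degree $0$. Translations act trivially on $\Gr^PH^*_{\CC^*}(X)$. This module is free over $H^*_{\CC^*}(\mathrm{pt})=\CC[\epsilon]$, and at $\epsilon=0$ it gives $\Gr^PH^*(X)$. At $\epsilon=1$ it is $W$-equivariantly isomorphic to $L$. Here the $D_\xi$ come from operators of cohomological degree $2$ and perverse degree $1$, and the $x_\lambda$ from operators of cohomological degree $0$ and perverse degree $-1$.
\end{enumerate}
\end{thm}

In \cite{OY} the module $L$ appears as the invariants of a certain group acting on the cohomology. For our slope $p/h$ these invariants are everything, because $\dim H^*(X)=p^n$. We have also applied the Fourier automorphism exchanging the $x$'s and the $D$'s, which fixes $L$ up to isomorphism \cite{BEG}.

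\begin{defn}
The {\sf rational parking space} $\Park(\Phi,p)$ is the bigraded $W$-module $\Gr^PH^*(X)$, where $\Gr^P_iH^{2j}(X)$ has weight $q^{\delta-j}t^{i-j}$. The {\sf rational $q,t$-Catalan number} $\Cat(\Phi,p;q,t)$ is the Hilbert series of its $W$-invariants.
\end{defn}

Let $F^\geo_j\subseteq L$ be the image of the part of cohomological degree at most $2j$. By Theorem~\ref{quoted}(3), this is an admissible filtration by graded subspaces, with $F^\geo_{-1}=0\neq F^\geo_0$. The $W$-module $\Gr^P_iH^{2j}(X)$ is the part of $\gr_jL$ of polynomial degree $2\delta-i$. In other words,
\begin{equation}
\label{dictionary}
\text{the part of $\gr_jL$ of polynomial degree $e$ has weight $q^{\delta-j}t^{2\delta-j-e}$.}
\end{equation}

\section{Rational Parking Functions}
\label{Parking}

In this section $\Phi$ has type $B_n$ or $C_n$ with $n\geq2$, or type $D_n$ with $n\geq3$. Put $\kappa=c$ in types $B$ and $C$, where $h=2n$, and $\kappa=0$ in type $D$, where $h=2n-2$. Then $p$ is odd and
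\begin{equation}
\label{line}
p=2\kappa+2c(n-1).
\end{equation}
We will often use the following consequence of coprimality:
\begin{equation}
\label{coprime}
\text{no integer $u$ with $0<|u|<p$ lies in $c\ZZ$.}
\end{equation}

\subsection{Statistics}
A {\sf parking function} is a word $\mu\in\PF:=\{0,1,\dots,p-1\}^n$. We write $|\mu|=\sum\mu_i$. To break ties we set $\tilde\mu_i=\mu_i-\frac{i}{n+1}$. The {\sf rank} and the {\sf weight} of the $i$th letter are
$$r_i=\#\{j:\tilde\mu_j\leq\tilde\mu_i\},\qquad w_i(\mu)=\mu_i-2c(r_i-1).$$
We picture $\mu$ as a lattice path from $(0,0)$ to $(p-1,n)$ whose north step in row $r_i$ lies on the line $x=\mu_i$ and has label $i$. Turning the picture through half a turn and reversing the labels gives
$$\mu^*=(p-1-\mu_n,\dots,p-1-\mu_1).$$

\begin{defn}
For $m\geq1$ let $\leg(i,m)=\#\{j:\tilde\mu_i-2m<\tilde\mu_j<\tilde\mu_i\}$. Define
\begin{align*}
\dinv(\mu)&=\#\{(i,m):1\leq m\leq\mu_i/2,\ \leg(i,m)=\lfloor m/c\rfloor\},\\
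\area(\mu)&=\#\{(i,u):1\leq u\leq\mu_i,\ u\text{ even},\ u>2cr_i\}\\
&\qquad+\#\{(i,u):1\leq u\leq\mu_i,\ u\text{ odd},\ u>2\kappa+2c(r_i-1)\},
\end{align*}
and $\stat(\mu)=\area(\mu)+\dinv(\mu)$.
\end{defn}

In types $B$ and $C$ we have simply $\area(\mu)=\sum_i(\mu_i-\lfloor pr_i/n\rfloor)_+$. This measures how far the path strays below the diagonal of the $p\times n$ rectangle.

\subsection{The Shuffle Formula}
The hyperoctahedral group is generated by the sign changes $\zeta_1,\dots,\zeta_n$ and the transpositions $\tau_i=(i,i+1)$. It equals $W$ in types $B$ and $C$, and contains $W$ in type $D$.

\begin{thm}
\label{main}
Let $\Phi$ have type $B_n$, $C_n$ or $D_n$, and let $p$ be any positive integer coprime to $h$.
\begin{enumerate}
\item The Hilbert series of $\Park(\Phi,p)$ is
\begin{equation}
\label{formula}
\sum_{\mu\in\PF}q^{\stat(\mu)}t^{\stat(\mu^*)}.
\end{equation}
\item The action of $W$ extends to the hyperoctahedral group, with the following character. Let $0\leq e\leq n$ and $J\subseteq\{1,\dots,n-1\}\setminus\{e\}$. Consider the subspace on which $\zeta_1,\dots,\zeta_e$ and the $\tau_i$ with $i\in J$ act by $1$, and $\zeta_{e+1},\dots,\zeta_n$ act by $-1$. Its Hilbert series is the part of \eqref{formula} in which $\mu_1,\dots,\mu_e$ are even, $\mu_{e+1},\dots,\mu_n$ are odd, and $w_i(\mu)<w_{i+1}(\mu)$ for all $i\in J$.
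\end{enumerate}
\end{thm}

The series in (2) are the monomial coefficients of the Frobenius characteristic in two alphabets $Y,Z$, so they determine the character. In terms of Gessel's fundamental quasisymmetric functions $\mathcal F$, that characteristic is
$$\sum_{e=0}^n\ \sum_{\substack{\mu_1,\dots,\mu_e\text{ even}\\ \mu_{e+1},\dots,\mu_n\text{ odd}}}q^{\stat(\mu)}t^{\stat(\mu^*)}\,\mathcal F_{\mathrm{Des}(w_1,\dots,w_e)}(Y)\,\mathcal F_{\mathrm{Des}(w_{e+1},\dots,w_n)}(Z).$$

For the invariants, $\dinv$ becomes the partition statistic of Loehr and Warrington \cite{LW}, up to a boundary term. Given a weakly increasing $\mu\in\PF$, let $\lambda$ be the partition with parts $\lambda_r=\lfloor\mu_r/2\rfloor$, and put
$$\cstat(\mu)=\area(\mu)-\#\{r:\lambda_r>cr\}+\#\Big\{\text{cells of }\lambda:\ \frac{\arm}{\leg+1}<c<\frac{\arm+1}{\leg}\Big\}.$$
Here $\arm$ and $\leg$ have their usual meaning for a cell, and division by zero gives $\infty$.

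\begin{cor}
\label{catalan}
We have $\Cat(\Phi,p;q,t)=\sum_\mu q^{\cstat(\mu)}t^{\cstat(\mu^*)}$. The sum is over weakly increasing $\mu\in\PF$ whose letters are all even in types $B$ and $C$, and all of one parity in type $D$.
\end{cor}

For example, write $\langle m\rangle=(q^m-t^m)/(q-t)$. For $B_4$ and $p=5$, which is not $\pm1$ modulo $h=8$, the fifteen paths give
$$\Cat(B_4,5;q,t)=\langle9\rangle+qt\langle5\rangle+q^2t^2.$$
For $D_3$ and $p=3$, the words $000,002,022,222,111$ give $t^3+qt^2+q^2t+q^3+qt$. This is the $q,t$-count of $(4,3)$-Dyck paths, as it should be since $D_3=A_3$.

\begin{proof}
We apply Theorem~\ref{main}(2) with $e=n$ (and also $e=0$ in type $D$) and $J=\{1,\dots,n-1\}$. Exchanging unequal adjacent letters exchanges their weights, and equal adjacent letters have increasing weights. So each multiset of letters has exactly one arrangement $\mu$ with increasing weights, and then $\mu^*$ also has increasing weights. The area depends only on the multiset, so it remains to compute $\dinv(\mu)$.

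Fix the letter $i$ of rank $r$. For $0\leq\ell\leq r$ put $g_\ell=\lambda_r-\lambda_{r-\ell}$, with $\lambda_0=0$, and put $f_\ell=\lfloor c\ell\rfloor$. The letter of rank $r-\ell$, for $1\leq\ell<r$, is counted by $\leg(i,m)$ if $g_\ell<m$, or if $g_\ell=m$ and it has the smaller label. In the latter case, having the smaller label means having the smaller weight, that is, $\ell<m/c$. So when $\lfloor m/c\rfloor=\ell$, we have $\leg(i,m)=\ell$ exactly if $\ell<r$ and $g_\ell\leq m\leq g_{\ell+1}$. Our letter therefore contributes
$$\sum_{\ell=0}^{r-1}\#\{m: g_\ell\leq m\leq g_{\ell+1},\ f_\ell<m\leq f_{\ell+1}\}$$
to $\dinv(\mu)$. In the corresponding row of $\lambda$, the cells with leg $\ell$ that are counted in $\cstat$ are those with $g_\ell\leq\arm<g_{\ell+1}$ and $f_\ell\leq\arm\leq f_{\ell+1}$. Their number exceeds the $\ell$th summand above by $[g_\ell\leq f_\ell]-[g_{\ell+1}\leq f_{\ell+1}]$. These differences add up to $[\lambda_r>cr]$.
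\end{proof}

\subsection{Basic Properties}
We will recognize $\stat$ by its behavior under two moves. For $1\leq i<n$ put $b_i(\mu)=w_{i+1}(\mu)-w_i(\mu)$. Define an isometry $\pi$ of $\RR^n$, and a function $z$ on $\PF$, by
$$\pi(u_1,\dots,u_n)=(u_2,\dots,u_n,u_1+1),\qquad z(\mu)=w_1(\mu)+1-2\kappa[\mu_1\text{ even}].$$
The following facts are immediate from \eqref{line} and \eqref{coprime}.
\begin{itemize}
\item The number $w_i(\mu)$ determines $\mu_i$. So the points $w(\mu)\in\RR^n$ are distinct.
\item If $\mu_i=\mu_{i+1}$ then $b_i(\mu)=2c$. Otherwise $b_i(\mu)\neq0,\pm2c$ and $w(\tau_i\mu)=\tau_iw(\mu)$.
\item If $\mu_1=p-1$ then $z(\mu)=0$. Otherwise $z(\mu)\neq0$ and $w(\pi\mu)=\pi w(\mu)$.
\item Every $\mu\in\PF$ can be reached from $(0,\dots,0)$ by the moves $\tau_i$ and $\pi$, staying in $\PF$.
\end{itemize}

\begin{prop}
\label{moves}
\begin{enumerate}
\item If $\mu_i\neq\mu_{i+1}$ and $b_i(\mu)>0$, then
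$$\stat(\mu)-\stat(\tau_i\mu)=[\mu_i\equiv\mu_{i+1}\bmod2\text{ and }b_i(\mu)<2c].$$
\item If $\mu_1<p-1$, then $\stat(\pi\mu)-\stat(\mu)=[z(\mu)>0]$.
\item We have $\stat(\mu^*)=\stat(\mu)+\delta-|\mu|$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), let $\nu$ be the one of $\mu,\tau_i\mu$ with $\nu_i>\nu_{i+1}$, and let $\ell=r_i-r_{i+1}$ be computed in $\nu$. The exchange does not alter the area. It alters no leg unless $\nu_i-\nu_{i+1}=2m$ is even. In that case just one leg changes, namely that of the larger letter at $m$, which goes from $\ell-1$ to $\ell$. Since $b_i(\nu)=2c\ell-2m$, we get
$$\stat(\nu)-\stat(\tau_i\nu)=[0<b_i(\nu)<2c]-[-2c<b_i(\nu)<0],$$
which gives (1).

For (2), observe that under $\pi$ no difference of two perturbed letters crosses an integer. So every letter keeps its rank and its legs, and we need only account for the new value $u=\mu_1+1$. If $u$ is odd, it adds $[z(\mu)>0]$ to the area. If $u=2m$, it adds $[m>cr_1]$ to the area. It also creates a pair with leg $r_1-1$, which adds $[c(r_1-1)<m<cr_1]$ to $\dinv$. The total is again $[z(\mu)>0]$.

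For (3), we have $w_i(\mu^*)=2\kappa-1-w_{n+1-i}(\mu)$. Hence $b_{n-i}(\mu^*)=b_i(\mu)$ and $z((\pi\mu)^*)=-z(\mu)$. Also $(\tau_i\mu)^*=\tau_{n-i}\mu^*$ and $\pi((\pi\mu)^*)=\mu^*$. By (1) and (2), the quantity $\stat(\mu^*)-\stat(\mu)+|\mu|$ is unchanged by both moves, so it is constant. Its values at $\mu$ and $\mu^*$ add up to $|\mu|+|\mu^*|=2\delta$.
\end{proof}

\section{Energy}
\label{Energy}

\subsection{Filtered Vector Spaces}
\label{Filtered}
In this subsection $L$ is any finite-dimensional vector space with a filtration $F$. If $g$ preserves $F$, put
$$\deg(g)=\sum_jj\tr(g\mid\gr_jL),\qquad\deg L=\deg(1).$$
Subspaces and quotients carry induced filtrations, and these degrees are additive along any $g$-stable flag.

Suppose that $L$ has a basis $(v_\omega)$ indexed by a finite set $\Omega$ of points in $\RR^n$. Call $\eta\in\RR^n$ {\sf generic} if its distances to these points are distinct. For such $\eta$ and $0\neq v\in L$, let $\lead(v)$ be the point of the support of $v$ nearest to $\eta$. The nonzero vectors of a subspace $U$ have exactly $\dim U$ different leads. Define
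$$d^\eta(\omega)=\min\{j:\omega\in\lead(F_j)\}.$$
Equivalently, list the basis from the farthest point to the nearest. The numbers $d^\eta(\omega)$ are then the degrees of the successive quotients of the resulting flag. In particular they add up to $\deg L$.

The function $\eta\mapsto d^\eta$ is constant on the chambers of a finite hyperplane arrangement. At almost every point of a facet of a simplex, we define $d^\eta$ as the limit from inside the simplex.

\begin{lem}
\label{convexity}
Let $\Delta\subset\RR^n$ be an $n$-simplex with barycentric coordinates $b_0,\dots,b_n$, and let $\Delta_i$ be the facet $b_i=0$. Then
$$\deg L\leq\sum_{i=0}^n\ \avg_{\eta\in\Delta_i}\ \sum_{\omega\in\Omega}d^\eta(\omega)\,b_i(\omega).$$
If equality holds, then $d^\eta$ is the same for all generic $\eta\in\Delta$.
\end{lem}

\begin{proof}
For $S\subseteq\Omega$ let $L_S$ be the span of the corresponding basis vectors. Let $\eta,\eta'$ be generic. Taking leads with respect to $\eta'$ gives $\dim(F_j\cap L_S)\leq\#\{\omega\in S:d^{\eta'}(\omega)\leq j\}$. Hence $\sum_Sd^{\eta'}\leq\deg L_S$. If $S$ consists of the $|S|$ points farthest from $\eta$, then $\deg L_S=\sum_Sd^\eta$. Summation by parts now gives
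\begin{equation}
\label{greedy}
\sum_\omega d^{\eta'}(\omega)\,|\omega-\eta|^2\leq\sum_\omega d^{\eta}(\omega)\,|\omega-\eta|^2,
\end{equation}
with equality only if $d^{\eta'}=d^\eta$.

Consider the convex piecewise linear function
$$g(\eta)=\max_{\eta'}\sum_\omega d^{\eta'}(\omega)\big(\tfrac12|\omega|^2-\langle\omega,\eta\rangle\big).$$
By \eqref{greedy}, at a generic $\eta$ the maximum is attained at $\eta'=\eta$, so $\nabla g=-\sum d^\eta(\omega)\,\omega$ there. Apply the divergence theorem to each domain of linearity inside $\Delta$. It shows that the outward flux of $\nabla g$ through $\partial\Delta$ is the sum, over the interior creases of $g$, of the area of the crease times the jump in the normal derivative. By convexity the flux is nonnegative, and it vanishes only if $g$ is affine on $\Delta$.

The facet $\Delta_i$ has outward unit normal $-\nabla b_i/|\nabla b_i|$ and area $n\operatorname{vol}(\Delta)|\nabla b_i|$. So the flux divided by $n\operatorname{vol}(\Delta)$ is
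$$\sum_i\avg_{\eta\in\Delta_i}\sum_\omega d^\eta(\omega)\big(b_i(\omega)-b_i(0)\big).$$
Since $\sum_ib_i(0)=1$, this proves the inequality. If $g$ is affine on $\Delta$, then \eqref{greedy} is an equality for all generic $\eta,\eta'\in\Delta$.
\end{proof}

The next lemma evaluates the contribution of a facet that is a mirror.

\begin{lem}
\label{wall}
Let $\alpha$ be a nonconstant affine function on $\RR^n$, let $s$ be the reflection in $\alpha=0$, and let $c'>0$. Suppose that the operator $v_\omega\mapsto\alpha(\omega)v_\omega$ maps $F_j$ into $F_{j+1}$ for all $j$. Let $\sigma$ be an involution of $L$ preserving $F$. Suppose that $\Omega$ is partitioned into
\begin{itemize}
\item singletons $\{\omega\}$ with $s\omega\notin\Omega$, $\alpha(\omega)=c'$ and $\sigma v_\omega=v_\omega$, and
\item pairs $\{\omega,s\omega\}$ with $0<\alpha(\omega)\neq c'$, such that $\sigma$ preserves the span of $v_\omega$ and $v_{s\omega}$, but neither vector is an eigenvector of $\sigma$.
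\end{itemize}
Let $\eta$ be generic with $\alpha(\eta)>0$, and sufficiently close to a general point of the mirror. Then there are numbers $e_\omega\in\{-1,0,1\}$, one for each pair, such that $d^\eta(s\omega)-d^\eta(\omega)=|e_\omega|$ and
\begin{equation}
\label{wallformula}
\sum_{\omega\in\Omega}d^\eta(\omega)\alpha(\omega)-c'\deg(\sigma)=\sum_{\text{pairs}}\big(c'e_\omega-\alpha(\omega)|e_\omega|\big).
\end{equation}
Each summand on the right is at most $(c'-\alpha(\omega))_+$, with equality only if $e_\omega=[\alpha(\omega)<c']$. If all $e_\omega\geq0$, then $\dim F_j^\sigma=\#\{\omega\in\Omega:\alpha(\omega)>0,\ d^\eta(\omega)\leq j\}$.
\end{lem}

\begin{proof}
At a general point of the mirror, only mirror images are equidistant. So the two members of a pair are consecutive in order of distance from $\eta$. We obtain a flag of $L$ that is stable under $\sigma$ and $\alpha$, and whose quotients are the lines and planes given by the singletons and pairs. A singleton contributes zero to the left side of \eqref{wallformula}.

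In the plane of a pair, the induced filtration is split by the two eigenlines of $\sigma$. Let $d_+$ and $d_-$ be their degrees, and put $e_\omega=d_--d_+$. The operator $\alpha$ preserves neither eigenline and raises degrees by at most one, so $|e_\omega|\leq1$. The farther vector $v_{s\omega}$ lies on neither eigenline. Hence $d^\eta(s\omega)=\max(d_+,d_-)$ and $d^\eta(\omega)=\min(d_+,d_-)$. So the pair contributes $-\alpha(\omega)|e_\omega|+c'e_\omega$. The remaining claims follow at once.
\end{proof}

\subsection{The Extremal Filtration}
We return to an arbitrary root system $\Phi$ and to the module $L$ of Section~\ref{Numbers}. Put
$$\Theta=1-\frac{2c}{n}\sum_{\alpha\in\Phi^+}s_\alpha.$$
For dual bases we have $n\Theta=\sum_i(D_ix_i-x_iD_i)$, so $\Theta$ has trace zero on $L$.

\begin{defn}
The {\sf energy} of an admissible filtration is $E(F)=\deg(\Theta)=-\sum_j\tr(\Theta\mid F_j)$.
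\end{defn}

The energy is unchanged by shifting the indices. Termwise sums and intersections of admissible filtrations are admissible, and
\begin{equation}
\label{modular}
E(F+F')+E(F\cap F')=E(F)+E(F').
\end{equation}

\begin{thm}
\label{extremal}
For every $\Phi$, every $p$ coprime to $h$, and every admissible filtration $F$ of $L$,
$$E(F)\leq M:=\sum_{i=0}^na_i\sum_{i\text{-pairs }\{\omega,s_i\omega\}}\big(c-|\alpha_i(\omega)|\big)_+.$$
Equality holds if and only if $F$ is a shift of $F^\geo$.
\end{thm}

\begin{proof}
{\bf A basis indexed by $\Omega$.} We make $L$ into a module for the trigonometric Cherednik algebra. This device is due to Cherednik \cite{Cherednik}; compare \cite{VV}. For $\xi\in V^*$ let
$$Y_\xi=D_\xi-c\sum_{\alpha\in\Phi^+}\xi(\alpha^\vee)\Big(\frac1{1-\exp(-x_{\alpha^\vee})}-\frac1{x_{\alpha^\vee}}\Big)(1-s_\alpha)+\xi(\omega_0).$$
Put $Y_{\xi+m}=Y_\xi+m$, and let $s_0$ act as $\exp(x_{\theta^\vee})s_\theta$. The expression in large parentheses is a power series and the $x_\lambda$ are nilpotent on $L$, so these operators act on $L$. The $Y$'s are the Dunkl--Cherednik operators. They commute, and they satisfy
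$$s_iY_\varphi-Y_{s_i\varphi}s_i=c\,\frac{\varphi-s_i\varphi}{\alpha_i}\qquad(0\leq i\leq n)$$
for all affine functions $\varphi$; see \cite{Opdam}. Note that $s_0$ preserves $F$, and that $Y_\varphi F_j\subseteq F_{j+1}$.

Say that $v$ has weight $\omega$ if $Y_\varphi v=\varphi(\omega)v$ for all $\varphi$. The vector $1$ has weight $\omega_0$. If $v\neq0$ has weight $\omega$ and $\alpha_i(\omega)\neq0$, then $s_iv-(c/\alpha_i(\omega))v$ has weight $s_i\omega$. This vector is nonzero unless $\alpha_i(\omega)=\pm c$. Since pairs connect $\Omega$, every $\omega\in\Omega$ is a weight. Since $|\Omega|=\dim L$, we get a basis of weight vectors $v_\omega$. The hypotheses of Lemma~\ref{wall} now hold with $\alpha=\alpha_i$, $\sigma=s_i$ and $c'=c$.

{\bf The inequality.} The $x_\lambda$ are nilpotent on each $\gr_jL$, so $\deg(s_0)=\deg(s_\theta)$. For each root length, the sum of the $a_i$ over the simple affine roots of that length is $2/n$ times the number of positive roots of that length. Indeed, this is $h=2|\Phi^+|/n$ in the simply laced types. The two sums are $2n-2$ and $2$ in types $B_n$ and $C_n$, both are $6$ in type $F_4$, and both are $3$ in type $G_2$. Reflections in roots of equal length are conjugate, so
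\begin{equation}
\label{affineenergy}
E(F)=\deg L-c\sum_{i=0}^na_i\deg(s_i).
\end{equation}
Apply Lemma~\ref{convexity} to the closed alcove, whose barycentric coordinates are the $a_i\alpha_i$. Applying Lemma~\ref{wall} to each facet gives $E(F)\leq M$.

{\bf The filtration $F^\geo$ attains the bound.} Translations act trivially on $\Gr^PH^*(X)$. So for $F^\geo$, all the traces in \eqref{affineenergy} can be computed from the action of $\hat W$ on $H^*(X)$. Theorem~\ref{quoted}(1,2) gives $\deg L=\sum\dim(\omega)$ and $\deg(s_i)=\sum\operatorname{sgn}(\alpha_i(\omega))\dim(\omega)$. Using $\sum a_i\alpha_i=1$, we get
$$E(F^\geo)=\sum_ia_i\sum_{\omega\in\Omega}\dim(\omega)\big(\alpha_i(\omega)-c\operatorname{sgn}\alpha_i(\omega)\big).$$
The terms with $\alpha_i(\omega)=c$ vanish. By \eqref{dimstep}, each $i$-pair contributes $(c-|\alpha_i(\omega)|)_+$ to the inner sum. Thus $E(F^\geo)=M$.

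{\bf Uniqueness.} Suppose $E(F)=M$. By the equality cases of the two lemmas, $d^\eta$ is constant on $A$ and satisfies the recurrence \eqref{dimstep}. So it differs from $\dim(\cdot)$ by a constant integer. Consequently the numbers $\deg L$, for all filtrations of energy $M$, are congruent modulo $p^n$.

Shift $F$ so that $F_j\subseteq F^\geo_j$ for all $j$, but $F_j\not\subseteq F^\geo_{j-1}$ for some $j$. Put $F'_j=F_j+F^\geo_{j-1}$. By \eqref{modular} and the inequality, $E(F')=M$. We have $F^\geo_{j-1}\subseteq F'_j\subseteq F^\geo_j$, and the first inclusion is strict for some $j$. So the value of $\deg L$ for $F'$ exceeds its value for $F^\geo$ by at least $0$ and by less than $p^n$. By the congruence the two values agree, and hence $F'=F^\geo$. Induction on $j$ now gives $F_j=F^\geo_j$.
\end{proof}

Thus the bigrading of Oblomkov and Yun can be read off from the Cherednik module alone.

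\begin{cor}
\label{duality}
The bigraded modules $\Park(B_n,p)$ and $\Park(C_n,p)$ are isomorphic. In type $D_n$, the filtration $F^\geo$ is stable under the hyperoctahedral group.
\end{cor}

\begin{proof}
The module $L$, its admissible filtrations and their energies are the same for $B_n$ and for $C_n$. In type $D_n$, each $\zeta_i$ normalizes $W$, the $x$'s and the $D$'s. So it acts on $L$ and permutes the admissible filtrations, preserving the energy. In both cases we apply Theorem~\ref{extremal}. The shift is fixed by the condition $F_{-1}=0\neq F_0$.
\end{proof}

\section{The Classical Types}
\label{Classical}

We now prove Theorem~\ref{main}. By Corollary~\ref{duality} we may assume that $\Phi$ is $C_n$ or $D_n$.

\subsection{A Second Bound}
Let $x_i$ and $D_i$ be the coordinates and Dunkl operators for the standard orthonormal basis. The {\sf Dunkl--Opdam operators}, slightly renormalized, are
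$$\mathbf w_i=D_ix_i+c\sum_{j<i}(i,j)(1+\zeta_i\zeta_j)+\kappa(1+\zeta_i)-1.$$
Put $R=x_n\tau_{n-1}\cdots\tau_1$ and $R'=\tau_1\cdots\tau_{n-1}D_n$. We use the following relations from \cite{DO} and \cite[\S\S4--5]{Griffeth}. The $\mathbf w_i$ and the $\zeta_j$ all commute, $\tau_i$ commutes with $\mathbf w_j$ for $j\neq i,i+1$, and
\begin{gather*}
\mathbf w_i\tau_i=\tau_i\mathbf w_{i+1}-c(1+\zeta_i\zeta_{i+1}),\qquad R'R=\mathbf w_1+1-\kappa(1+\zeta_1),\\
\mathbf w_iR=R\mathbf w_{i+1},\qquad \mathbf w_{i+1}R'=R'\mathbf w_i.
\end{gather*}
In the last line $1\leq i\leq n$ and $\mathbf w_{n+1}=\mathbf w_1+1$.

Say that $v\in L$ has {\sf type} $\mu\in\PF$ if $\mathbf w_iv=w_i(\mu)v$ and $\zeta_iv=(-1)^{\mu_i}v$ for all $i$. The vector $1$ has type $(0,\dots,0)$. Suppose $v\neq0$ has type $\mu$. If $\mu_1<p-1$, then $Rv$ has type $\pi\mu$, and it is nonzero because $R'Rv=z(\mu)v$. The vector
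$$\tau_iv-[\mu_i\equiv\mu_{i+1}\bmod 2]\,\frac{2c}{b_i(\mu)}\,v$$
has eigenvalues $\tau_iw(\mu)$. If $\mu_i\neq\mu_{i+1}$, it is nonzero and has type $\tau_i\mu$. So every type occurs. Since $|\PF|=\dim L$, we obtain a basis $(v_\mu)_{\mu\in\PF}$, where $v_\mu$ has type $\mu$ and polynomial degree $|\mu|$. These are the nonsymmetric Jack polynomials. If $\mu_i=\mu_{i+1}$, then $\tau_iw(\mu)$ is not of the form $w(\mu')$, so $\tau_iv_\mu=v_\mu$.

We apply Subsection~\ref{Filtered} to this basis, placing $v_\mu$ at the point $w(\mu)$. Fix an irrational number $\eta_0$ and let
$$\Delta=\{\eta\in\RR^n:\eta_0\leq\eta_1\leq\dots\leq\eta_n\leq\eta_0+1\}.$$
Its barycentric coordinates are $b_i=\eta_{i+1}-\eta_i$ for $0\leq i<n$, and $b_n=\eta_0+1-\eta_n$. Define
$$M'_1=\sum_{i=1}^{n-1}\ \sum_{\{\mu,\tau_i\mu\}}\big(2c-|b_i(\mu)|\big)_+,\qquad M'_2=\sum_{\mu\in\PF}z(\mu)_+,$$
where the inner sum is over pairs with $\mu_i\neq\mu_{i+1}$ and $\mu_i\equiv\mu_{i+1}\bmod2$.

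\begin{prop}
\label{second}
Let $F$ be an admissible filtration that is stable under the hyperoctahedral group. Then $E(F)\leq M'_1+M'_2$. If equality holds, then $d=d^\eta$ is the same for all generic $\eta\in\Delta$, the function $d+\stat$ is constant on $\PF$, and
\begin{equation}
\label{rankone}
\dim F_j^{\tau_i}=\#\{\mu:b_i(\mu)>0,\ d(\mu)\leq j\}\qquad(1\leq i<n).
\end{equation}
\end{prop}

\begin{proof}
Counting reflections gives $E(F)=\deg L-2c\sum_{i=1}^{n-1}\deg(\tau_i)-2\kappa\deg(\zeta_1)$. We bound $\deg L$ by Lemma~\ref{convexity}.

On the facet $\Delta_i$ with $1\leq i<n$, use Lemma~\ref{wall} with $\alpha=b_i$, $\sigma=\tau_i$ and $c'=2c$. If $\mu_i$ and $\mu_{i+1}$ have opposite parity, then the plane of the pair $\{\mu,\tau_i\mu\}$ is irreducible under $\tau_i$ and $\zeta_i$. Its filtration therefore has a single jump, and $e_\mu=0$. So these facets together contribute at most $2c\sum\deg(\tau_i)+M'_1$.

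The map $\pi$ carries $\Delta_0$ isometrically onto $\Delta_n$. Almost all points of these two facets are generic, since $\eta_0$ is irrational and the $w(\mu)$ are rational. Their joint contribution is the average over $\eta\in\Delta_0$ of
\begin{equation}
\label{ends}
\sum_\mu d^\eta(\mu)\big(w_1(\mu)+1\big)-\sum_\mu d^{\pi\eta}(\mu)\,w_n(\mu).
\end{equation}
We have $w_1(\mu)+1=z(\mu)+\kappa(1+(-1)^{\mu_1})$. Similarly $w_n(\mu)=z'(\mu)+\kappa(1-(-1)^{\mu_n})$, where $z'(\mu)=z(\pi^{-1}\mu)$ if $\mu_n>0$ and $z'(\mu)=0$ if $\mu_n=0$. For any generic $\eta$ we have $\sum d^\eta(\mu)(-1)^{\mu_i}=\deg(\zeta_i)=\deg(\zeta_1)$. So \eqref{ends} equals
$$2\kappa\deg(\zeta_1)+\sum_{\mu_1<p-1}z(\mu)\big(d^\eta(\mu)-d^{\pi\eta}(\pi\mu)\big).$$
Let $\mu_1<p-1$. If $v\in F_j$ has lead $\mu$ with respect to $\eta$, then $Rv\in F_j$ has lead $\pi\mu$ with respect to $\pi\eta$. If $v\in F_j$ has lead $\pi\mu$ with respect to $\pi\eta$, then $R'v\in F_{j+1}$ has lead $\mu$ with respect to $\eta$. Hence $d^\eta(\mu)-d^{\pi\eta}(\pi\mu)\in\{0,1\}$, and \eqref{ends} is at most $2\kappa\deg(\zeta_1)+M'_2$. This proves the inequality.

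Suppose equality holds. Then $d$ is constant on $\Delta$ by Lemma~\ref{convexity}. Moreover $d(\mu)-d(\pi\mu)=[z(\mu)>0]$ whenever $\mu_1<p-1$. For $\mu_i\neq\mu_{i+1}$ and $b_i(\mu)>0$ we get
$$d(\tau_i\mu)-d(\mu)=e_\mu=[\mu_i\equiv\mu_{i+1}\bmod2\text{ and }b_i(\mu)<2c].$$
By Proposition~\ref{moves}, the function $d+\stat$ is constant. Since all $e_\mu\geq0$, Lemma~\ref{wall} gives \eqref{rankone}.
\end{proof}

\subsection{Comparing the Bounds}

\begin{prop}
\label{agree}
In types $C_n$ and $D_n$ we have $M=M'_1+M'_2$.
\end{prop}

\begin{proof}
We express both sides through volumes of slices of a simplex. The basic fact is that on an $n$-simplex with uniform measure of mass $1$, a barycentric coordinate has density $n$ at $0$.

Give $pA$ the uniform measure of mass $p^n$, and let $\nu_\alpha$ be the density of a linear form $\alpha$. An $i$-pair corresponds to a common facet of two alcoves of $pA$. If this facet lies in the hyperplane $\alpha=m$, then $|\alpha_i(\omega)|=|m-\alpha(\omega_0)|$, and the facet contributes $na_i$ to $\nu_\alpha(m)$. Therefore
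\begin{equation}
\label{slices}
M=\frac1n\sum_{\alpha\in\Phi^+}\sum_{m=1}^{p-1}\big(c-|m-\alpha(\omega_0)|\big)_+\,\nu_\alpha(m).
\end{equation}
Choose coordinates in which the positive roots are $(t_j\pm t_i)/2$ for $i<j$, together with the $t_i$ in type $C$. The $i$th coordinate of $\omega_0$ is $\kappa+2c(i-1)$. In type $C$, the closure of $pA$ is
$$\Sigma=\{0\leq t_1\leq\dots\leq t_n\leq p\}.$$
In type $D$ it is the union of the four images of $\Sigma$ under $t_1\mapsto-t_1$ and $t_n\mapsto2p-t_n$. These reflections fix $\omega_0$ and permute the affine roots. So in both types we may compute \eqref{slices} using the uniform measure of mass $p^n$ on $\Sigma$. This is the image of Lebesgue measure on $[0,p]^n$ under sorting. Write $M=M_1+M_2$, where $M_1$ comes from the roots $(t_j-t_i)/2$.

{\bf Claim:} {\it $M_1=M'_1$.}

For $\mu\in\PF$, sort the coordinates of the points $\mu+u$ with $1>u_1>\dots>u_n>0$. This gives a simplex of mass $1$, and these simplices tile $\Sigma$. Consider the pairs $\{\mu,\tau_i\mu\}$, for all $i$, in which the exchanged letters have ranks $r<r'$ and differ by $2m>0$. They correspond to the facets of the tiling in the hyperplane $t_{r'}-t_r=2m$. So their number is $\nu_\alpha(m)/2n$, where $\alpha=(t_{r'}-t_r)/2$. Each of them contributes $2(c-|m-\alpha(\omega_0)|)_+$ to $M'_1$. This proves the claim.

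{\bf Claim:} {\it $M_2=M'_2$.}

Put $k=(p-1)/2$ and $B_j(u)=\binom{n-1}{j}u^j(p-u)^{n-1-j}$. Define
$$P(u)=\sum_jB_j(u)(u-2cj)_+,\qquad Q(u)=\sum_jB_j(u)(u-2\kappa-2cj)_+.$$
There are $B_j(u)$ words with $\mu_1=u-1$ and $r_1=j+1$. Hence
\begin{equation}
\label{m2prime}
M'_2=\sum_{m=1}^k\big(P(2m)+Q(2m-1)\big).
\end{equation}

In $M_2$ the terms for $m$ and $p-m$ agree, by the symmetry $t_i\mapsto p-t_{n+1-i}$. Fix $1\leq m\leq k$, and define a linear functional on Laurent polynomials by $\Lambda(y^e)=(m-\kappa-ce)_+$. For $\alpha=(t_i+t_j)/2$ with $i\leq j$ we have
$$\big(c-|m-\alpha(\omega_0)|\big)_+=\Lambda\big((1-y)^2y^{i+j-3}\big).$$
Suppose that two coordinates of a point of the cube are $m-s$ and $m+s$, with ranks $i<j$. Then $i+j-3$ is twice the number of coordinates below $m-s$, plus the number between $m-s$ and $m+s$. Therefore
\begin{align*}
\sum_{i<j}\nu_{(t_i+t_j)/2}(m)\,y^{i+j-3}
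&=2n(n-1)\int_0^m\big((m-s)y^2+2sy+p-m-s\big)^{n-2}ds\\
&=2n\,\frac{(my^2+p-m)^{n-1}-(2my+p-2m)^{n-1}}{(1-y)^2}.
\end{align*}
Put $N=(my^2+p-m)^{n-1}$. The roots $(t_i+t_j)/2$ with $i<j$ thus contribute $2\Lambda(N)-Q(2m)$ to the $m$th term of $M_2$. In type $D$ we have $2\Lambda(N)=P(m)+Q(m)$. In type $C$ we have $\sum_i\nu_{t_i}(m)y^{2i-3}=ny^{-1}N$, so the roots $t_i$ contribute $\Lambda((y^{-1}-2+y)N)$. Adding this to $2\Lambda(N)$ gives $\Lambda(y^{-1}N)+\Lambda(yN)=P(m)+Q(m)$ again. In both types,
\begin{equation}
\label{m2}
M_2=2\sum_{m=1}^k\big(P(m)+Q(m)-Q(2m)\big).
\end{equation}

Finally, \eqref{line} gives $Q(p-u)=\sum_jB_j(u)(2cj-u)_+$. Hence
$$P(u)-Q(p-u)=\sum_jB_j(u)(u-2cj)=2\kappa p^{n-2}u.$$
Use this to eliminate $P$. Then both \eqref{m2prime} and \eqref{m2} become $2\sum_{m=1}^kQ(2m-1)+2\kappa p^{n-2}k(k+1)$.
\end{proof}

\subsection{The Character}

\begin{proof}[Proof of Theorem~\ref{main}]
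Take $F=F^\geo$. By Theorem~\ref{extremal}, Corollary~\ref{duality} and Proposition~\ref{agree}, equality holds in Proposition~\ref{second}. So $d+\stat$ is constant. The nonzero ideal $F_0$ of $L$ contains the socle, which is spanned by $v_\mu$ for $\mu=(p-1,\dots,p-1)$. Since $F_{-1}=0$, this $\mu$ has $d(\mu)=0$. It has $\stat(\mu)=\delta$ by Proposition~\ref{moves}(3). Therefore $d=\delta-\stat$.

Both $F$ and the basis $(v_\mu)$ respect the polynomial grading. So the part of $\gr_jL$ of polynomial degree $e$ has dimension $\#\{\mu:d(\mu)=j,\ |\mu|=e\}$. By \eqref{dictionary} and Proposition~\ref{moves}(3), each $\mu$ contributes
$$q^{\stat(\mu)}t^{\stat(\mu)+\delta-|\mu|}=q^{\stat(\mu)}t^{\stat(\mu^*)}.$$
This proves (1).

For (2), fix a generic $\eta$ in the interior of $\Delta$. Define the lead of a nonzero element of $\gr_jL$ to be the farthest of the leads of its lifts to $F_j$. This is the lead with respect to the flag induced on $\gr_jL$, whose steps are indexed by the $\mu$ with $d(\mu)=j$. So a subspace of $\gr_jL$ has as many leads as its dimension. If $v\in F_j$ has lead $\mu$ and $d(\mu)=j$, then the class of $v$ also has lead $\mu$. Projecting a lift onto a graded component, or onto a joint eigenspace of the $\zeta_i$, only shrinks its support. So leads respect the polynomial degree and the eigenvalues of the $\zeta_i$.

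Suppose $v\in L$ is fixed by $\tau_i$. Then its support contains both members of a pair $\{\mu,\tau_i\mu\}$, or neither. The member nearer to $\eta$ is the one with $b_i>0$. Hence
$$\lead(F_j^{\tau_i})\subseteq\{\mu:b_i(\mu)>0,\ d(\mu)\leq j\},$$
and by \eqref{rankone} this is an equality. Passing to classes and comparing dimensions, we see that the leads of $(\gr_jL)^{\tau_i}$ are exactly the $\mu$ with $b_i(\mu)>0$ and $d(\mu)=j$.

Let $U\subseteq\gr L$ be the subspace described in (2), and let $S\subseteq\PF$ be the set of words described there. We have shown that every lead of $U$ lies in $S$. It remains to check that $\dim U=|S|$.

The forms of degree $p$ that define $L$ span a copy of the reflection representation of the hyperoctahedral group. In type $D$ we know this only for the subgroup $W$, which leaves two possible extensions. But the basis $(v_\mu)$ shows that the $\zeta_i$ have the same joint eigenvalues on these forms as on $x_1^p,\dots,x_n^p$, and this rules out the other extension. By the Koszul resolution, $L\cong\CC[x]/(x_1^p,\dots,x_n^p)$ as representations of the hyperoctahedral group. So $\dim U$ is the number of orbits of $\langle\tau_i:i\in J\rangle$ on the words with the prescribed parities. Exchanging unequal adjacent letters exchanges their weights, and equal adjacent letters have increasing weights. Hence each orbit meets $S$ exactly once.
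\end{proof}

\subsection{Open Problems}
Setting $t=1$ in Theorem~\ref{main} and using Theorem~\ref{quoted}(1), we find that
$$\sum_{\mu\in\PF}q^{\stat(\mu)}=\sum_{\omega\in\Omega}q^{\delta-\dim(\omega)}.$$
Our proof of this identity compares a single weighted average of the two statistics, and it gives no bijection.

\begin{problem}
Find a bijection from $\PF$ to the alcoves of $pA$ that carries $\stat$ to $\delta-\dim$.
\end{problem}

The number $\Cat(B_n,2k+1)=\binom{n+k}{n}$ is symmetric in $n$ and $k$, much like the rational Catalan numbers of type $A$. Corollary~\ref{catalan} gives $\Cat(B_4,5;q,t)=\Cat(B_2,9;q,t)$.

\begin{problem}
Decide whether $\Cat(B_n,2k+1;q,t)=\Cat(B_k,2n+1;q,t)$ whenever both sides are defined.
\end{problem}

Theorem~\ref{extremal} holds in every type, but Section~\ref{Classical} needs a homogeneous basis of $L$.

\begin{problem}
Find a substitute for the Dunkl--Opdam basis in types $E$ and $F$.
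\end{problem}

\end{document}
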